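\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
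\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tors}{Tors}

\begin{document}

\title[Euler characteristics of $\Q_p$-local systems]{Euler characteristics of $\Q_p$-local systems on proper rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Euler characteristic of a pro-\'etale $\Q_p$-local system on a proper rigid space over a complete algebraically closed extension $C$ of $\Q_p$. The cohomology groups are Banach--Colmez spaces, and we prove that the alternating sum of their $C$-dimensions is zero. More generally, we prove that for a vector bundle on the relative Fargues--Fontaine curve, taking cohomology multiplies both the rank and the degree by the Euler characteristic of the space. This extends a result of Hansen on the rank. We then show that the even cohomology of a local system is finite-dimensional exactly when the odd cohomology is, and that the determinant of cohomology in a smooth proper family is a rank-$1$ local system.
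\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $X$ be a proper rigid space over $C$. By work of Scholze~\cite{Sc1}, a $\Q_p$-local system on $X$ has finite-dimensional cohomology if it contains a $\Z_p$-lattice. However, many local systems of analytic origin, such as those coming from uniformizations and period maps, contain no lattice. The study of their cohomology was begun by Kedlaya--Liu~\cite{KL3}. It can be infinite-dimensional even when $X$ is the projective line.

The appropriate finiteness theorem was proved by Ansch\"utz--Le Bras--Mann~\cite{ALBM} for smooth $X$, and by Li--Nizio\l--Reinecke--Zavyalov~\cite{LNRZ} in general: the groups $H^n(X,\LL)$ are the $C$-points of Banach--Colmez spaces. Such a space has two additive invariants~\cite{Co}, written $\Dim=(\dim,\hgt)$ and normalized by $\Dim C=(1,0)$ and $\Dim\Q_p=(0,1)$. The Euler characteristic of $\LL$ is therefore a pair of integers. We determine this pair. Write $\chi(X)\coloneqq\sum_n(-1)^n\dim_{\Q_p}H^n(X,\Q_p)$.

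\begin{thm}\label{thm: local systems}
Let $X$ be a proper rigid space over $C$, and let $\LL$ be a pro-\'etale $\Q_p$-local system of rank $r$ on $X$. Then
\[ \sum_n(-1)^n\Dim H^n(X,\LL)=\bigl(0,\;r\chi(X)\bigr). \]
\end{thm}

For smooth $X$, the second coordinate was computed by Hansen, in a remark in his list of open problems which is reported in~\cite[\S1.2]{LNRZ}. The first coordinate measures the infinite-dimensional part of the cohomology. To our knowledge it had not been determined for general $\LL$, even on curves. As an example, the rank-$2$ Gross--Hopkins local system on $\mathbf{P}^1$ has $H^0=0$, $H^1=C^2/B^{\varphi^2=p}$ and $H^2=B^{\varphi^2=p}$ (see~\cite[\S1.1]{ALBM}). The last two have Dimensions $(1,-2)$ and $(1,2)$, so the alternating sum is $(0,4)$.

We deduce Theorem~\ref{thm: local systems} from a Riemann--Roch formula. A local system defines a vector bundle on the relative Fargues--Fontaine curve $\FF_X$, and the cohomology of any vector bundle $\cE$ on $\FF_X$ is a perfect complex $\cH_X(\cE)$ on the Fargues--Fontaine curve of $C$.

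\begin{thm}\label{thm: main}
Let $X$ be a proper rigid space over $C$, and let $\cE$ be a vector bundle on $\FF_X$ of constant rank and degree. Then
\[ \deg\cH_X(\cE)=\chi(X)\deg\cE\qquad\text{and}\qquad\rk\cH_X(\cE)=\chi(X)\rk\cE. \]
\end{thm}

Hansen's argument uses the fiber of $\cH_X(\LL)$ at the point $\infty$ of the curve, which sees the rank but not the degree. Our method is to compute the degree in characteristic $p$. After extending the coefficients to a perfectoid field, we choose an $\cO^+$-lattice in $\cE$ which is locally trivial modulo a small power $p^\eps$, and we show that the degree of the cohomology depends only on this reduction. Modulo $p^\eps$ there is an absolute Frobenius. It multiplies the degree of the cohomology by $p$, and it acts on the Grothendieck ring of bundles as the $p$th Adams operation. Comparing eigenvalues, we find that $\deg\cH_X(\cE)=\deg\cH_X(\det\cE)$. We then treat line bundles separately, using the overconvergent cohomology of Le Bras~\cite{LB2} and Bosco~\cite{Bo}.

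The use of Frobenius as an Adams operation is classical for schemes; see for example~\cite{GS} and~\cite{PR}. Vector bundles over $\cO^+/p$ have been studied by Zavyalov~\cite{Za} and Heuer~\cite{He}, and the finiteness theorem we need for them comes from Mann's work~\cite{Ma}.

Finally, we give two applications.

\begin{cor}\label{cor: parity}
In the situation of Theorem~\ref{thm: local systems}, $\bigoplus_{n\text{ even}}H^n(X,\LL)$ is finite-dimensional over $\Q_p$ if and only if $\bigoplus_{n\text{ odd}}H^n(X,\LL)$ is. If $X$ is a curve, the Banach--Colmez spaces $H^1(X,\LL)$ and $H^2(X,\LL)$ have the same $C$-dimension.
\end{cor}

\begin{cor}\label{cor: determinant}
Let $g\colon\cX\rightarrow\cS$ be a smooth proper morphism of rigid spaces over a non-archimedean extension $K$ of $\Q_p$, and let $\LL$ be a $\Q_p$-local system on $\cX$. Then the determinant of the direct image of $\LL$ on $\FF_{\cS}$ comes from a rank-$1$ $\Q_p$-local system on $\cS$. In particular, if $\cS=\Spa K$, it is a continuous character of the absolute Galois group of $K$.
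\end{cor}

The cohomology of a bundle modulo $p^\eps$ is not a perfect complex, so it has no determinant in the usual sense. We construct a substitute in the appendix.

\begin{remark}
The prime $p$ is arbitrary. We do not assume that $X$ is algebraic or defined over a discretely valued field, and we impose no $p$-adic Hodge-theoretic condition on $\LL$.
\end{remark}

\section{Background}

\subsection{The Fargues--Fontaine curve}

We refer to~\cite{FF}, \cite{KL1} and~\cite[Chapter II]{FS} for the following. Fix $p^\flat\in C^\flat$ with $(p^\flat)^\sharp=p$. Let $T=\Spa(R,R^+)$ be affinoid perfectoid over $C$, and let $I=[a,b]\subset(0,\infty)$ have rational endpoints. We let $Y_{T,I}\subset\Spa W(R^{\flat+})$ be the annulus
\[ 0\neq\lvert[p^\flat]\rvert^b\leq\lvert p\rvert\leq\lvert[p^\flat]\rvert^a, \]
and we let $\BB_I(T)$ be its ring of functions. The Witt vector Frobenius induces $\varphi\colon\BB_I\xrightarrow{\sim}\BB_{pI}$, and $\FF_T$ is the quotient of $\bigcup_IY_{T,I}$ by $\varphi^{\Z}$.

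When $T=\Spa C$, we write $Y_I$, $B_I$ and $\FF$. The rings $B_I$ are principal ideal domains. The point $\infty\in\FF$ is cut out by $\xi\coloneqq p-[p^\flat]$, and Fontaine's element $t$ has simple zeros at the $\varphi$-translates of this point and no other zeros. The degree identifies $\Pic(\FF)$ with $\Z$, and $K_0(\FF)$ is generated by $\cO$ and the skyscraper sheaf at $\infty$.

A vector bundle $\cE$ on $\FF_X$ is a compatible family of vector bundles on $\FF_T$, for $T\rightarrow X$ affinoid perfectoid. It gives finite locally free $\BB_I$-modules $\cE_I$ on the $v$-site $X_v$. The rank and degree of the geometric fibers of $\cE$ are locally constant on $X$. The functor $\LL\mapsto\LL\otimes\cO$ identifies $\Q_p$-local systems with the vector bundles whose fibers are semistable of slope $0$ \cite[Corollary II.2.20]{FS}, and we use the same letter for both.

We write $\cH_X(\cE)$ for the system of complexes $R\Gamma(X_v,\cE_I)$, with their restriction and Frobenius maps. When these complexes are perfect and compatible with base change in $I$, we regard $\cH_X(\cE)$ as a perfect complex on $\FF$.

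\begin{thm}[{\cite[\S1.2]{ALBM}, \cite[\S\S1.1--1.3]{LNRZ}}]\label{thm: finiteness}
\leavevmode
\begin{enumerate}
\item Let $g\colon\cX\rightarrow\cS$ be a smooth proper morphism of rigid spaces over a non-archimedean extension of $\Q_p$, and let $\cE$ be a vector bundle on $\FF_{\cX}$. Then the complexes $Rg_{v\ast}\cE_I$ form a perfect complex on $\FF_{\cS}$, compatibly with base change on $\cS$.
\item Let $X$ be proper over $C$ and let $\LL$ be a $\Q_p$-local system. Then $\cH_X(\LL)$ is a perfect complex on $\FF$, with fiber $R\Gamma(X_v,\LL\otimes\widehat{\cO}_X)$ at $\infty$. The Banach--Colmez space $H^n(X,\LL)$ is the $n$th cohomology of this complex on $\FF$, in the sense of~\cite{LB1}, and it vanishes for $n>2\dim X$.
\end{enumerate}
\end{thm}

Checking on the two generators of $K_0(\FF)$, we obtain
\begin{equation}\label{eqn: Dim}
\sum_n(-1)^n\Dim H^n(X,\LL)=\bigl(\deg\cH_X(\LL),\,\rk\cH_X(\LL)\bigr).
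\end{equation}
If $X$ is smooth, the primitive comparison theorem~\cite[Theorem 5.1]{Sc1} applied to the fiber at $\infty$ gives
\begin{equation}\label{eqn: rank trivial}
\rk\cH_X(\cO)=\chi(X).
\end{equation}

\subsection{Perfectoid coefficients}\label{subsec: coefficients}

From now until the end of \S\ref{sec: rank one}, $X$ is smooth, proper and connected of dimension $d$.

Let $E$ be the completion of $\Q_p(p^{1/p^\infty})$. All exponents $\eps,\eta$ lie in $\Z[1/p]$, and almost mathematics is taken with respect to the maximal ideal of $\cO_E$. The space $S\coloneqq\FF\times_{\Q_p}E$ is perfectoid. The annulus $S_I\coloneqq Y_I\times_{\Q_p}E$ is affinoid perfectoid, with ring $A_I\coloneqq B_I\widehat\otimes_{\Q_p}E$ and $A_I^+=A_I^\circ$. Its tilt is the perfection of a closed annulus over $C^\flat$ \cite[\S II.1]{FS}.

If $I=[a,b]$ with $a<b<pa$, we call $I$ \emph{short}, and we regard $S_I$ as an open subspace of $S$. We fix a cover $S=S_1\cup S_2$ given by two short intervals contained in $(0,1]$, such that $S_0\coloneqq S_1\cap S_2$ is a disjoint union of two annuli given by short intervals. We write $S_i=\Spa(A_i,A_i^+)$.

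Consider the morphism of diamonds
\[ f\colon Z\coloneqq(X^\diamond\times\Spd E)/\varphi_X^{\Z}\longrightarrow S. \]
For short $I$, we have $Z_I\coloneqq f^{-1}(S_I)=X^\diamond\times_{\Spa C^\flat}S_I^\flat$. In particular, $Z$ is spatial. We set $Z_i\coloneqq f^{-1}(S_i)$. The map $Z\rightarrow\Spd E$ equips the quasi-pro-\'etale site of $Z$ with sheaves $\cO^+\subset\cO$ of $\cO_E$-algebras. All sheaves on $Z$ will live on this site. A vector bundle $\cE$ on $\FF_X$ pulls back to a finite locally free $\cO$-module $\cE_E$.

We will use the following standard facts (see~\cite[\S\S7, 8, 11]{Sc3} and~\cite[Theorem 3.5.8]{KL2}).
\begin{enumerate}
\item[(a)] On an affinoid perfectoid space $\Spa(R,R^+)$, the sheaf $\cO^+$ is almost acyclic, and finite locally free $\cO$-modules come from finite projective $R$-modules. If the space is strictly totally disconnected, then every cover is refined by a limit of split covers, so $\cO^+$ is acyclic and $\cO^+/p^\eps$ has sections $R^+/p^\eps$.
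\item[(b)] There are arbitrarily fine covers $T_0\rightarrow Z$ whose \v{C}ech nerves $T_\bullet$ consist of strictly totally disconnected spaces. The map $\lvert T_0\rvert\rightarrow\lvert Z\rvert$ is a quotient map. Hence the locus where finitely many sections of a finite locally free $\cO^+/p^\eps$-module form a basis is open in $\lvert Z\rvert$.
\item[(c)] If $0<\eps\leq1$, then $\cO^+/p^\eps$ is an $\F_p$-algebra, and $x\mapsto x^p$ induces an isomorphism $\cO^+/p^{\eps/p}\xrightarrow{\sim}\cO^+/p^\eps$.
\end{enumerate}

\begin{lemma}\label{lemma: base change E}
For short $I$, the natural map $R\Gamma(X_v,\cE_I)\otimes^{\mathbf{L}}_{B_I}A_I\rightarrow R\Gamma(Z_I,\cE_E)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Let $T'_\bullet$ be the \v{C}ech nerve of a strictly totally disconnected quasi-pro-\'etale cover of $X$. The complex of Banach spaces $N\coloneqq\cE_I(T'_\bullet)$ computes $R\Gamma(X_v,\cE_I)$. The affinoid perfectoid spaces $Y_{T'_\bullet,I}\times_{\Q_p}E$ form the \v{C}ech nerve of a cover of $Z_I$, so $N\widehat\otimes_{\Q_p}E$ computes $R\Gamma(Z_I,\cE_E)$. By Theorem~\ref{thm: finiteness}, there is a quasi-isomorphism $Q\rightarrow N$ from a bounded complex of finite free $B_I$-modules. Its cone is strictly exact by the open mapping theorem, so it remains exact after applying $\widehat\otimes_{\Q_p}E$.
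\end{proof}

Our determinants will only be defined up to signs and principal units. We therefore introduce the sheaf
\[ \cG\coloneqq\cO_S^\times/\pm(1+\cO_S^{\circ\circ}) \]
on $\lvert S\rvert$, where $\cO_S^{\circ\circ}$ is the sheaf of topologically nilpotent functions. This still detects degrees:

\begin{lemma}\label{lemma: degree detected}
The homomorphism $\Z=\Pic(\FF)\rightarrow H^1(\lvert S\rvert,\cG)$ is injective.
\end{lemma}
\begin{proof}
The ring $A_I$ is the completed union of the principal ideal domains $B_I\otimes\Q_p(p^{1/p^n})$. By approximation, finite projective $A_I$-modules are free, and every unit of $A_I$ is congruent modulo $1+A_I^{\circ\circ}$ to a unit of one of these subrings. For $s\in I$, let $v_s$ be the Gauss valuation with $v_s([p^\flat])=1$ and $v_s(p)=s$. If $x\in A_I^\times$, then $v_s(x)$ and $v_s(x^{-1})$ are both concave in $s$, so $v_s(x)$ is affine in $s$, with slope $w(x)\in\Z[1/p]$. The slope is preserved by restriction and by $\varphi$.

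A line bundle on $S$ is trivial on $S_1$ and $S_2$, so it is given by units $x',x''$ on the two components of $S_0$. The difference $w(x')-w(x'')$ defines a homomorphism $\Pic(S)\rightarrow\Z[1/p]$, which sends $\cO(1)$ to $\pm1$.

Suppose $\cO(n)$ has trivial image in $H^1(\lvert S\rvert,\cG)$. Then it comes from the cohomology of $\pm(1+\cO_S^{\circ\circ})$, which is uniquely $\ell$-divisible for any prime $\ell\nmid2p$. Thus $n$ is divisible in $\Z[1/p]$ by every power of $\ell$, so $n=0$.
\end{proof}

\subsection{Charts}\label{subsec: charts}

For quasi-compact opens $U,W\subset Z$, we write $U\Subset W$ if the closure of $U$ lies in $W$. In that case, since $Z\smallsetminus W$ is quasi-compact, there is a quasi-compact open $V$ with
\begin{equation}\label{eqn: complement}
V\cap U=\emptyset\qquad\text{and}\qquad V\cup W=Z.
\end{equation}

The generizations of a point of $\lvert Z\rvert$ form a chain ending at a rank-$1$ point. Suppose $y$ is a rank-$1$ point whose closure $\overline{\{y\}}$ lies in $W$. Then $\overline{\{y\}}$ is stable under generization, so it has no generization in common with $Z\smallsetminus W$. Two such closed subsets of a spectral space have disjoint quasi-compact open neighborhoods, so $\overline{\{y\}}\subset U$ for some $U\Subset W$.

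Let $\Gamma\coloneqq\Z_p^d$. A \emph{chart} is a quasi-compact open $W\subset Z$ together with a pro-\'etale $\Gamma$-torsor $\widetilde W\rightarrow W$ such that $\widetilde W$ is affinoid perfectoid. By~\cite[Lemmas 5.2 and 5.3]{Sc1}, $X$ is covered by affinoids, each of which has closure contained in an affinoid $X'$ with toric coordinates. Extracting $p$-power roots of the coordinates makes $X'^{\diamond}\times_{\Spa C^\flat}S_I^\flat$ into a chart, for any short $I$. Thus $Z$ is covered by opens $U$ such that $U\Subset W$ for some chart $W$.

\section{Cohomology modulo $p^\eps$}

\begin{definition}
Let $0<\eps\leq1$. An \emph{$\eps$-bundle} on an open subspace $U\subset Z$ is an $\cO^+/p^\eps$-module which is finite free on each member of an open cover of $\lvert U\rvert$.

Let $U$ be quasi-compact and let $\cF$ be a finite locally free $\cO$-module on $U$. A \emph{lattice} in $\cF$ is a finite locally free $\cO^+$-submodule $\cM$ with $\cM[1/p]=\cF$. We say that $\cM$ is \emph{good} if $\cM/p^\eps$ is an $\eps$-bundle for some $\eps$.
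\end{definition}

A lattice is only required to be free on a quasi-pro-\'etale cover, so goodness is a genuine condition. It follows from (b) that the kernel of a surjection of $\eps$-bundles is an $\eps$-bundle.

We wish to show that a good lattice modulo $p^\eps$ determines $\deg\cH_X(\cE)$. The finiteness property we use is Mann's weak almost perfectness, with a bound on the amplitude.

\begin{definition}\label{def: approximable}
Let $\Lambda$ be an $\cO_E$-algebra. An object $P\in D(\Lambda)$ is \emph{approximable} if there is an integer $c$ such that, for every $\eta>0$, the map $p^\eta\colon P\rightarrow P$ factors through a complex of finite free $\Lambda$-modules concentrated in degrees $[-c,c]$.
\end{definition}

\begin{prop}\label{prop: approximable}
Let $\cN$ be an $\eps$-bundle on $Z$, and put $\Lambda_i\coloneqq A_i^+/p^\eps$. Then $R\Gamma(Z_i,\cN)$ is approximable over $\Lambda_i$. For $0<\eps'\leq\eps$, the maps
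\[ R\Gamma(Z_i,\cN)\otimes^{\mathbf{L}}_{\Lambda_i}\Lambda_0\rightarrow R\Gamma(Z_0,\cN),\qquad R\Gamma(Z_i,\cN)\otimes^{\mathbf{L}}_{\Lambda_i}\Lambda_i/p^{\eps'}\rightarrow R\Gamma(Z_i,\cN/p^{\eps'}) \]
are almost isomorphisms.
\end{prop}
\begin{proof}
We first check that $R\Gamma(Z_i,\cN)$ is almost zero outside a finite range of degrees. By Mayer--Vietoris, it suffices to do so for a quasi-compact open in a chart. Since $\Gamma$ has cohomological dimension $d$, we may replace this open by its preimage in $\widetilde W$. There the cohomology is almost computed by a finite cover by rational subsets on which $\cN$ is free.

We now use~\cite[Theorems 1.2.1, 1.2.4--1.2.6 and 1.2.8]{Ma}. These results provide a six-functor formalism of solid almost modules over $\cO^+$ modulo a pseudouniformizer, satisfying proper base change and the projection formula. On an affinoid perfectoid space of weakly perfectly finite type over a totally disconnected one, such as $S_i^\flat$, the category is that of solid almost modules over the ring of sections. Moreover, $X^\diamond\rightarrow\Spa C^\flat$ and its base changes are cohomologically smooth, and modulo $p^\flat$ the dualizing complex is a Tate twist of the unit, shifted by $2d$.

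Our intervals lie in $(0,1]$, so over $S_i$ the sheaf $\cO^+/p^\eps$ is a quotient of $\cO^{\flat+}/p^\flat$, and these statements apply to $f\colon Z_i\rightarrow S_i$. By descent along a cover as in (b), $f_\ast\cN$ is the discrete almost module attached to $R\Gamma(Z_i,\cN)$. The two almost isomorphisms are then proper base change and the projection formula.

In any six-functor formalism, a proper and cohomologically smooth direct image preserves dualizable objects. Thus $f_\ast\cN$ is dualizable, with dual $f_\ast(\cN^\vee)[2d]$. Both are discrete and bounded, so Lemma~\ref{lemma: criterion} shows that $R\Gamma(Z_i,\cN)$ is approximable.
\end{proof}

Let $\HH$ be the group of sequences in $H^1(\lvert S\rvert,\cG)$, modulo those which are eventually zero. Let $h\in\HH\otimes\Q$ be the class of the constant sequence $\cO(1)$. By Lemma~\ref{lemma: degree detected}, $h\neq0$.

By Proposition~\ref{prop: approximable}, the three complexes $R\Gamma(Z_i,\cN)$ form an $\eps$-system in the sense of \S\ref{app: determinants}. Theorem~\ref{thm: determinant} attaches to this system an element of $\HH$, and we denote its image in $\HH\otimes\Q$ by $\delta(\cN)$. We write $F^\ast\cN$ for the pullback of $\cN$ along the Frobenius endomorphism of $\cO^+/p^\eps$.

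\begin{cor}\label{cor: delta}
The function $\delta$ has the following properties.
\begin{enumerate}
\item It is additive in short exact sequences of $\eps$-bundles.
\item If $0<\eps'\leq\eps$, then $\delta(\cN/p^{\eps'})=\delta(\cN)$.
\item We have $\delta(F^\ast\cN)=p\,\delta(\cN)$.
\item If $\cE$ is a vector bundle on $\FF_X$, and $\cM\subset\cE_E$ is a lattice such that $\cM/p^\eps$ is an $\eps$-bundle, then $\delta(\cM/p^\eps)=\deg\cH_X(\cE)\cdot h$.
\end{enumerate}
\end{cor}
\begin{proof}
The first two assertions follow from Proposition~\ref{prop: approximable} and Theorem~\ref{thm: determinant}(1), (2). The bundle $F^\ast\cN$ is obtained by transporting $\cN/p^{\eps/p}$ along the isomorphism in (c), so the third follows from the second and Theorem~\ref{thm: determinant}(3).

For the last assertion, put $P_i\coloneqq R\Gamma(Z_i,\cM)$. This complex is derived $p$-complete, its derived reduction modulo $p^\eps$ is $R\Gamma(Z_i,\cM/p^\eps)$, and $P_i[1/p]=R\Gamma(Z_i,\cE_E)$. By Lemma~\ref{lemma: base change E}, $P_i[1/p]$ is the pullback of $\cH_X(\cE)$ to $S_i$. Thus $P_i$ is approximable over $A_i^+$, by Lemma~\ref{lemma: lift approximable}. The cone of $P_i\otimes^{\mathbf{L}}A_0^+\rightarrow P_0$ vanishes after inverting $p$ and is almost zero modulo $p^\eps$, so it is almost zero. We conclude by Theorem~\ref{thm: determinant}(2), (4).
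\end{proof}

\section{Good lattices}

In this section, we show that every finite locally free $\cO$-module on $Z$ contains a good lattice. The argument is modeled on the extension of coherent sheaves in Raynaud's theory of formal models, but we work directly on $Z$.

Any two lattices in $\cF$ are commensurable, and their sum is a lattice. Indeed, given local bases of both, a subset of their union whose determinant has maximal absolute value is a basis of the sum, by Cramer's rule. By (b), a lattice $\cM$ is good as soon as $\cM/p^\eps$ is generated by finitely many sections locally on the underlying topological space. It follows that sums, tensor products and duals of good lattices are good.

\subsection{Lattices in the structure sheaf}

If $\cI\subset\cO^+$ is a lattice in $\cO$, its \emph{unit locus} is the set of points at which $\cI=\cO^+$. On a quasi-compact open disjoint from the unit locus, local generators of $\cI$ are topologically nilpotent, so $\cI^k\subset p\cO^+$ there for $k\gg0$.

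\begin{lemma}\label{lemma: cutoff}
Every quasi-compact open $U\subset Z$ is the unit locus of a good lattice $\cI\subset\cO^+$ on $Z$.
\end{lemma}
\begin{proof}
The unit locus of a sum is the union of the unit loci, so we may assume that $U\Subset W$ for a chart $W$. Write $\widetilde W=\Spa(R,R^+)$. The preimage $\widetilde U$ of $U$ is a finite union of rational subsets $\{\lvert f_1\rvert,\ldots,\lvert f_m\rvert\leq\lvert g\rvert\}$. For each of them, consider the lattices
\[ \cJ\coloneqq(g,pf_1,\ldots,pf_m)\cO^+\qquad\text{and}\qquad\cJ'\coloneqq(g,f_1,\ldots,f_m)\cO^+ \]
on $\widetilde W$. The rational subset is the unit locus of $\cJ\cJ'^{-1}\subset\cO^+$. Both $\cJ$ and $\cJ'$ are unchanged by small perturbations of their generators, so they have finite $\Gamma$-orbits.

Let $\cI_0$ be the sum of all $\Gamma$-translates of all the $\cJ\cJ'^{-1}$. It descends to a lattice on $W$ with unit locus $U$. Clearing denominators, we may write $\cI_0=\cK_1\cK_2^{-1}$, where $\cK_1$ and $\cK_2$ are $\Gamma$-stable lattices generated by finitely many elements of $R$.

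We claim that any such lattice $\cK=(g_1,\ldots,g_n)\cO^+$ has a good power. Choose an open subgroup $\Gamma'\subset\Gamma$ which fixes every $g_j$ modulo $p\cK$, and let $N$ be its index. Let $\sigma_{j,l}$ be the $l$th elementary symmetric function of the $\gamma g_j$, where $\gamma$ runs over representatives of $\Gamma/\Gamma'$. Then $\sigma_{j,l}$ is a section of $\cK^l$ which is $\Gamma$-invariant modulo $p\cK^l$. At every point of $\widetilde W$ we have
\[ \max_\gamma\lvert\gamma g_j\rvert^{N!}=\max_{1\leq l\leq N}\lvert\sigma_{j,l}\rvert^{N!/l}. \]
Thus the elements $\sigma_{j,l}^{N!/l}$ generate $\cK^{N!}$, and modulo $p$ they descend to $W$. This proves the claim.

It follows that $\cI_0^k$ is good for sufficiently divisible $k$. Choose $V$ as in~\eqref{eqn: complement}. For large $k$ we have $\cI_0^k\subset p\cO^+$ on $V\cap W$, so we may glue $\cI_0^k+p\cO^+$ on $W$ to $p\cO^+$ on $V$.
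\end{proof}

\begin{lemma}\label{lemma: extension}
Let $U$ and $\cI$ be as in Lemma~\ref{lemma: cutoff}, and let $\cN$ be an $\eps$-bundle on $Z$. Then every section of $\cN$ over $U$ extends to a homomorphism $\cI^k\rightarrow\cN$ on $Z$, for $k\gg0$.
\end{lemma}
\begin{proof}
Choose $T_\bullet$ as in (b), such that on $T_0$ the bundle $\cN$ is free and $\cI$ is generated by a function $g$. Write $T_j=\Spa(R_j,R_j^+)$. The preimage of $U$ in $T_j$ is the rational subset $\lvert g\rvert=1$, and by (a) the sections of $\cO^+/p^\eps$ over it are $(R_j^+/p^\eps)[1/g]$. Hence
\[ \cN(U\times_ZT_j)=\varinjlim_k\Hom_{T_j}(\cI^k,\cN) \]
for $j=0,1$. The result follows by taking equalizers.
\end{proof}

\subsection{Existence of good lattices}

Let $\cF$ be a finite locally free $\cO$-module of rank $r$ on $Z$.

\begin{lemma}\label{lemma: local lattice}
If $y\in\lvert Z\rvert$ is a rank-$1$ point, then $\cF$ has a good lattice on a quasi-compact open containing $\overline{\{y\}}$.
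\end{lemma}
\begin{proof}
Choose a chart $W$ containing $\overline{\{y\}}$ and a lift $\tilde y\in\widetilde W=\Spa(R,R^+)$. Let $L$ be the completed residue field of $\tilde y$, and let $\Gamma_y\subset\Gamma$ be its stabilizer. The fiber $M$ of $\cF$ at $\tilde y$ is an $L$-vector space with a continuous semilinear action of $\Gamma_y$.

Any $\cO_L$-lattice in $M$ has finitely many translates, and their sum is a stable lattice. Its reduction modulo $\mathfrak{m}_L$ is a discrete module of characteristic $p$ over the pro-$p$ group $\Gamma_y$, so each of its non-zero quotients has a non-zero fixed vector. Hence $M$ has a basis $e_1,\ldots,e_r$ in which $\Gamma_y$ acts by integral matrices which are upper triangular and unipotent modulo $\mathfrak{m}_L$. By compactness, this holds modulo $p^\eta$ for some $\eta>0$. Choose $0<\eps<\eta'<\min(1,\eta/r)$, and replace $e_j$ by $p^{j\eta'}e_j$. Then the matrices become congruent to $1$ modulo $p^{\eta'}$.

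Let $\mathfrak{B}$ be the Berkovich spectrum of $R$. After a small perturbation, our basis extends to a basis $e$ of $\cF$ over the preimage of a neighborhood of $\tilde y$ in $\mathfrak{B}$. Consider the two pullbacks of $e$ to $\widetilde W\times_W\widetilde W=\widetilde W\times\Gamma$. Over some open neighborhood $\Omega$ of $\{\tilde y\}\times\Gamma_y$ in $\mathfrak{B}\times\Gamma$, both are defined, and they differ by a matrix congruent to $1$ modulo $p^\eps$.

As $N$ runs over the compact neighborhoods of $\tilde y$, the compact sets
\[ \{(z,\gamma)\in\mathfrak{B}\times\Gamma\mid z\in N,\ \gamma z\in N\} \]
have intersection $\{\tilde y\}\times\Gamma_y$. We may therefore choose $N$ so that this set lies in $\Omega$. Let $\widetilde U\subset\widetilde W$ be the preimage of the interior of $N$, and let $U$ be its image in $W$. The lattice spanned by $e$ on $\widetilde U$ descends to $U$, and so does the basis $e$ of its reduction modulo $p^\eps$. Finally, $U$ is open and contains the quasi-compact set $\overline{\{y\}}$, so we may shrink it to be quasi-compact.
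\end{proof}

\begin{prop}\label{prop: good lattice}
The module $\cF$ has a good lattice on $Z$.
\end{prop}
\begin{proof}
By Lemma~\ref{lemma: local lattice} and \S\ref{subsec: charts}, there are finitely many pairs $U_j\Subset W_j$ such that the $U_j$ cover $Z$ and $\cF$ has a good lattice $\cM_j$ on $W_j$. Choose $V_j$ as in~\eqref{eqn: complement}, and let $\cI_j$ be a good lattice with unit locus $U_j$. Choose $b$ such that $p^b\cM_j\subset\cM_i$ on $W_i\cap W_j$ for all $i,j$. Then choose $k$ such that $\cI_j^k\subset p^b\cO^+$ on $V_j$ for all $j$, and put $\cM_j'\coloneqq\cI_j^k\cM_j$. We have
\begin{equation}\label{eqn: absorb}
\cM_j'\subset\cM_i=\cM_i'\qquad\text{on }U_i\cap V_j\cap W_j.
\end{equation}

For a set $J$ of indices, let $\Omega_J\coloneqq\bigcap_{j\in J}W_j\cap\bigcap_{j\notin J}V_j$. These opens cover $Z$, and on $\Omega_J$ we have the good lattice $\sum_{j\in J}\cM_j'$. If $U_i$ meets $\Omega_J\cap\Omega_{J'}$, then $i\in J\cap J'$. On $U_i\cap\Omega_J\cap\Omega_{J'}$, every summand whose index lies in only one of $J$ and $J'$ is contained in $\cM_i'$, by~\eqref{eqn: absorb}. Thus these lattices agree on overlaps, and they glue.
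\end{proof}

\section{Reduction to the determinant}

Let $\mathsf{R}$ be the Grothendieck ring of algebraic representations of $\GL_r$ over $\F_p$, tensored with $\Q$. Taking characters identifies $\mathsf{R}$ with the ring of symmetric Laurent polynomials in $x_1,\ldots,x_r$ \cite{Se}. The Frobenius twist induces the endomorphism $\psi$ with $\psi(x_i)=x_i^p$. Let $\mathfrak{a}\subset\mathsf{R}$ be the augmentation ideal.

Let $\cN$ be an $\eps$-bundle of rank $r$ on $Z$. Applying a representation $\rho$ to its transition matrices gives an $\eps$-bundle $\rho(\cN)$. This construction is exact and compatible with tensor products. By Corollary~\ref{cor: delta}, we obtain a linear map
\[ \lambda\colon\mathsf{R}\rightarrow\HH\otimes\Q,\qquad\lambda(\rho)=\delta(\rho(\cN)), \]
which satisfies $\lambda\circ\psi=p\lambda$ and is unchanged if we decrease $\eps$.

\begin{lemma}\label{lemma: nilpotence}
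If $\cN$ is free on each of the quasi-compact opens $U_1,\ldots,U_m$, and these cover $Z$, then $\lambda(\mathfrak{a}^m)=0$.
\end{lemma}
\begin{proof}
We adapt the usual argument with supports in $K$-theory. Let $\cI_i$ be a good lattice with unit locus $U_i$, and decrease $\eps$ so that each $\cI_i/p^\eps$ is an $\eps$-bundle. It suffices to show that for representations $\rho_1,\ldots,\rho_m$ of dimensions $n_1,\ldots,n_m$, the product $\prod_i([\rho_i(\cN)]-n_i)$ vanishes in the Grothendieck ring of $\eps$-bundles.

By Lemma~\ref{lemma: extension}, for large $k$ a basis of $\rho_i(\cN)$ over $U_i$ extends to a homomorphism
\[ \alpha_i\colon(\cI_i^k/p^\eps)^{\oplus n_i}\rightarrow\rho_i(\cN). \]
The inclusion $\cI_i^k\subset\cO^+$ induces a homomorphism
\[ \beta_i\colon(\cI_i^k/p^\eps)^{\oplus n_i}\rightarrow(\cO^+/p^\eps)^{\oplus n_i}. \]
Both are isomorphisms over $U_i$, and $[\rho_i(\cN)]-n_i$ is the difference of the classes of their cones. The product is therefore a signed sum of classes of complexes $C_1\otimes\cdots\otimes C_m$, where $C_i$ is contractible over $U_i$. Such a complex is contractible over every $U_i$. Hence it is exact, and its class is zero.
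\end{proof}

\begin{prop}\label{prop: adams}
We have $\delta(\cN)=\delta(\det\cN)$.
\end{prop}
\begin{proof}
The substitution $x_i=\exp(z_i)$ identifies the $\mathfrak{a}$-adic completion of $\mathsf{R}$ with the ring of symmetric power series in $z_1,\ldots,z_r$. Thus $\mathsf{R}/\mathfrak{a}^m$ is a finite-dimensional algebra, graded by the degree in $z$, and $\psi$ acts on its degree-$j$ part by $p^j$. By Lemma~\ref{lemma: nilpotence}, $\lambda$ factors through this quotient for some $m$. Since $\lambda\circ\psi=p\lambda$, it vanishes in all degrees $j\neq1$. The standard representation and its determinant have characters $\sum_i\exp(z_i)$ and $\exp(\sum_iz_i)$, which agree in degree $1$.
\end{proof}

\begin{thm}\label{thm: reduction}
If $\cE$ is a non-zero vector bundle on $\FF_X$, then
\[ \deg\cH_X(\cE)=\deg\cH_X(\det\cE). \]
\end{thm}
\begin{proof}
By Proposition~\ref{prop: good lattice}, $\cE_E$ has a good lattice $\cM$. Then $\det\cM$ is a good lattice in $(\det\cE)_E$. Apply Proposition~\ref{prop: adams} to $\cM/p^\eps$, and use Corollary~\ref{cor: delta}(4) and the fact that $h\neq0$.
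\end{proof}

Applying this to a direct sum of two line bundles, we obtain:

\begin{cor}\label{cor: homomorphism}
The map $\cL\mapsto\deg\cH_X(\cL)$ is a homomorphism $\Pic(\FF_X)\rightarrow\Z$.
\end{cor}

\section{Cohomology of rank-$1$ local systems}\label{sec: rank one}

If $c$ is a $\Z$-torsor on $X$, we let $\LL_c$ be the rank-$1$ local system induced by $\Z\cong p^{\Z}\subset\Q_p^\times$. A profinite group has no non-zero continuous homomorphism to $\Z$, so $c$ is trivial on a neighborhood of the closure of each rank-$1$ point of $X$. We may thus also regard $\LL_c$ as a locally constant sheaf on $\lvert X\rvert$.

Let $\nu\colon X_v\rightarrow X_{\text{\'et}}$ be the natural morphism, and put
\[ \cK_I\coloneqq R\nu_\ast\BB_I\qquad\text{and}\qquad\cK_I'\coloneqq L\eta_t\cK_I, \]
where $L\eta$ is the d\'ecalage functor of~\cite[\S6]{BMS}. There are natural maps $\cK_I'\rightarrow\cK_I$, compatible with restriction and with $\varphi$.

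Since $X$ is proper, it has a canonical dagger structure~\cite{GK}. For a dagger affinoid $U\subset X$, set
\[ R\Gamma(U^\dagger,\cK_I')\coloneqq\varinjlim_{U'}R\Gamma(U'_{\text{\'et}},\cK_I'), \]
where $U'$ runs over the neighborhoods of the closure of $U$. This cohomology was introduced in~\cite{LB2}. We need the following finiteness theorem, which Bosco deduces from a comparison with Hyodo--Kato cohomology.

\begin{thm}[{\cite[Theorem 6.17]{Bo}}]\label{thm: bosco}
Suppose $C$ is the completed algebraic closure of a complete discretely valued field with perfect residue field. Then the complexes $R\Gamma(U^\dagger,\cK_I')$ form a perfect complex on $\FF$.
\end{thm}

\begin{prop}\label{prop: topological}
For every $\Z$-torsor $c$ on $X$, we have $\deg\cH_X(\LL_c)=0$.
\end{prop}
\begin{proof}
We first reduce to the case where $C$ is as in Theorem~\ref{thm: bosco}. By the spreading-out theorem of Conrad--Gabber~\cite[Corollary 13.16]{BMS}, $X$ is a fiber of a smooth proper morphism $\cX\rightarrow\cS$, where $\cS$ is affinoid over a complete discretely valued subfield $K\subset C$ with perfect residue field. Write $\cO_C$ as the union of its finitely generated subalgebras over a ring of definition of $\cO(\cS)$. This exhibits $\Spd C$ as a cofiltered limit of $K$-affinoids over $\cS$, and $\lvert X\rvert$ as the limit of the spaces underlying the corresponding base changes of $\cX$ \cite[Lemma 11.22]{Sc3}. After replacing $\cS$, we may therefore assume that $c$ extends to $\cX$. By Theorem~\ref{thm: finiteness}(1), the degree in question is the fiberwise degree of a line bundle on $\FF_{\cS}$, so it is locally constant on $\cS$. Hence we may replace $X$ by the connected components of a geometric fiber over a classical point.

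Choose $I=[a,pa]$ with $a<1<pa$, so that $\FF$ is obtained by gluing the two ends of $Y_I$. The element $t$ is a unit on both ends, and it generates the ideal $(\xi)\subset B_I$. The complex $\cK_I/\xi=R\nu_\ast\widehat{\cO}_X$ has cohomology sheaves $\Omega_X^j$, up to Tate twists~\cite[Proposition 3.23]{Sc2}.

Represent $\cK_I$ by a $\xi$-torsion-free complex $M$ in non-negative degrees, and put $M_j\coloneqq\eta_\xi M+\xi^jM$. Then $M_0=M$, and in each degree $M_j$ is eventually equal to $\eta_\xi M$. The quotient $M_j/M_{j+1}$ is zero in degrees less than $j$, is $M^j/\xi$ modulo cycles in degree $j$, and is $M/\xi$ in higher degrees. It is therefore quasi-isomorphic to $\tau^{>j}(M/\xi)$. Thus the cone of $\cK_I'\rightarrow\cK_I$ is an iterated extension of the sheaves $\Omega_X^j[-j]$, where $\Omega_X^j[-j]$ occurs $j$ times.

It follows that the complexes $R\Gamma(X_{\text{\'et}},\cK_I'\otimes\LL_c)$ define a perfect complex $\cH'(c)$ on $\FF$, which differs from $\cH_X(\LL_c)$ only at $\infty$, and that
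\begin{equation}\label{eqn: modification}
\deg\cH_X(\LL_c)=\deg\cH'(c)+\sum_j(-1)^jj\,\chi(X,\Omega_X^j\otimes\LL_c).
\end{equation}

We claim that the right side is independent of $c$. Twisting $\Omega_X^j$ by $c$ through the character $n\mapsto z^n$ gives a vector bundle on $X\times\mathbf{G}_m$. Its fibers at $z=1$ and $z=p$ are $\Omega_X^j$ and $\Omega_X^j\otimes\LL_c$, so these have the same coherent Euler characteristic.

Next, choose a finite cover of $X$ by dagger affinoids $U_\alpha$, such that $c$ is trivial near the closure of each of them. Take the alternating \v{C}ech complex for a family of neighborhoods of these closures, and pass to the colimit as the neighborhoods shrink. This gives $\cH'(c)$ a finite filtration, compatible with restriction and Frobenius, with graded pieces
\[ \bigoplus_{\alpha_0<\cdots<\alpha_q}R\Gamma\bigl((U_{\alpha_0}\cap\cdots\cap U_{\alpha_q})^\dagger,\cK_I'\bigr)[-q]. \]
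These are perfect complexes on $\FF$ by Theorem~\ref{thm: bosco}, and they are the same for $c$ and for the trivial torsor. This proves the claim.

Thus $\deg\cH_X(\LL_c)=\deg\cH_X(\cO)$, which is zero by Corollary~\ref{cor: homomorphism}.
\end{proof}

\begin{cor}\label{cor: line bundles}
If $\cL$ is a line bundle on $\FF_X$, then $\deg\cH_X(\cL)=\chi(X)\deg\cL$.
\end{cor}
\begin{proof}
Let $n=\deg\cL$. Then $\cL(-n)$ is a rank-$1$ local system. Since $\Q_p^\times=\Z_p^\times\times p^{\Z}$, we may write $\cL=\LL_0\otimes\LL_c\otimes\cO(n)$, where $\LL_0$ contains a $\Z_p$-lattice. By Corollary~\ref{cor: homomorphism}, we may treat the three factors separately.

The factor $\LL_c$ is covered by Proposition~\ref{prop: topological}. The local system $\LL_0^{\otimes(p-1)}$ has a $\Z_p$-lattice which is trivial modulo $p$. Tensoring it with $\cO^+$ gives a lattice with reduction $\cO^+/p$, so Corollary~\ref{cor: delta}(4) gives
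\[ (p-1)\deg\cH_X(\LL_0)=\deg\cH_X(\cO)=0. \]
Finally, $\cH_X(\cO(n))=\cH_X(\cO)\otimes\cO(n)$ has degree $n\chi(X)$, by~\eqref{eqn: rank trivial}.
\end{proof}

\section{The Euler characteristic formula and applications}

We now drop the assumption that $X$ is smooth and connected.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Suppose first that $X$ is smooth. We may assume that it is connected. The formula for the degree then follows from Theorem~\ref{thm: reduction} and Corollary~\ref{cor: line bundles}. Applying it to both $\cE$ and $\cE(1)$, we obtain
\[ \rk\cH_X(\cE)=\deg\cH_X(\cE(1))-\deg\cH_X(\cE)=\chi(X)\rk\cE. \]

In general, we use resolution of singularities and induction on $\dim X$, as in~\cite{LNRZ}. We may assume that $X$ is reduced, since this does not change $X_v$. By~\cite{Te}, there is a proper surjection $X'\rightarrow X$ with $X'$ smooth, which is an isomorphism outside a Zariski-closed subspace $D\subset X$, such that $D$ and its preimage $D'$ have dimension less than $\dim X$.

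The map $X'\rightarrow X$ is a $v$-cover, and $X'\times_XX'$ is $v$-covered by the diagonal and $D'\times_DD'$. Hence $X$ is the pushout of $X'\hookleftarrow D'\rightarrow D$ in $v$-sheaves, and for every abelian sheaf $\cF$ on $X_v$ there is a distinguished triangle
\[ R\Gamma(X_v,\cF)\rightarrow R\Gamma(X'_v,\cF)\oplus R\Gamma(D_v,\cF)\rightarrow R\Gamma(D'_v,\cF). \]
Taking $\cF=\Q_p$ gives $\chi(X)=\chi(X')+\chi(D)-\chi(D')$. Taking $\cF=\cE_I$ shows inductively that $\cH_X(\cE)$ is a perfect complex on $\FF$, and that its rank and degree satisfy the same relation. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: local systems}]
The vector bundle attached to $\LL$ has rank $r$ and degree $0$. Combine Theorem~\ref{thm: main} with~\eqref{eqn: Dim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: parity}]
The $C$-dimension of a Banach--Colmez space is non-negative, and it vanishes exactly when the $C$-points are finite-dimensional over $\Q_p$ \cite{Co}. By Theorem~\ref{thm: local systems}, the even and odd parts of the cohomology have the same $C$-dimension, which gives the first assertion. For the second, $H^0(X,\LL)$ is finite-dimensional because it embeds in a finite sum of stalks, and on a curve there is no cohomology above degree $2$.
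\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: determinant}]
By Theorem~\ref{thm: finiteness}(1), the determinant is a line bundle on $\FF_{\cS}$ whose formation commutes with base change. By Theorem~\ref{thm: main}, its geometric fibers have degree $0$. It therefore comes from a rank-$1$ local system, by~\cite[Corollary II.2.20]{FS}.
\end{proof}

\appendix

\section{Complements on approximable complexes}

\subsection{Criteria for approximability}

Let $\Lambda$ be an $\cO_E$-algebra, and write $P^\vee\coloneqq\RHom_\Lambda(P,\Lambda)$. We call $P$ \emph{almost bounded} if its cohomology is almost zero outside a finite range of degrees. If all of its cohomology is almost zero, then $p^\eta$ is the zero endomorphism of $P$ for every $\eta>0$, because it factors through $\mathfrak{m}_E\otimes_{\cO_E}P=0$.

\begin{lemma}\label{lemma: criterion}
An object $P\in D(\Lambda)$ is approximable if and only if $P$ and $P^\vee$ are almost bounded and
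\begin{equation}\label{eqn: dualizable}
P^\vee\otimes^{\mathbf{L}}_\Lambda P\rightarrow\RHom_\Lambda(P,P)
\end{equation}
is an almost isomorphism.
\end{lemma}
\begin{proof}
Suppose $p^\eta$ factors through a finite free complex $Q$ in degrees $[-c,c]$. Then $p^\eta$ kills the cohomology of $P$ and $P^\vee$ outside $[-c,c]$. Since $P^\vee\otimes Q=\RHom(P,Q)$, it also kills the cohomology of the cone of~\eqref{eqn: dualizable}.

Conversely, choose $c$ such that $P$ and $P^\vee$ are almost zero above degree $c$. Represent $\tau^{\leq c}P$ and $\tau^{\leq c}P^\vee$ by complexes $L$ and $L'$ of free modules in degrees at most $c$. For every $\eta>0$, the endomorphism $p^\eta$ of $P$ is the image of a degree-$0$ cycle in $L'\otimes L$. This cycle involves finitely many basis elements of $L$, all of degree at least $-c$. It therefore lies in $L'\otimes Q$, for a finite free subcomplex $Q\subset L$ in degrees $[-c,c]$, and it defines the required map $P\rightarrow Q$.
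\end{proof}

In the rest of the appendix, $A$ is one of the rings $A_i$ of \S\ref{subsec: coefficients}.

\begin{lemma}\label{lemma: lift approximable}
Let $P\in D(A^+)$ be derived $p$-complete. Suppose that $P\otimes^{\mathbf{L}}A^+/p^\eps$ is approximable over $A^+/p^\eps$, and that $P[1/p]$ is represented by a bounded complex of finite free $A$-modules. Then $P$ is approximable.
\end{lemma}
\begin{proof}
Suppose $M$ is a derived $p$-complete module such that $M/p^\eps$ is almost zero. For $0<\eta<\eps$, the derived complete module $p^\eta M$ is contained in $p^{\eps-\eta}(p^\eta M)$, so it vanishes. Applying this to the cohomology of $P$ and $P^\vee$, we see that both are almost bounded.

After rescaling differentials, we can find a bounded complex $Q$ of finite free $A^+$-modules and a map $Q\rightarrow P$ which is an isomorphism after inverting $p$. Each cohomology group of its cone is derived complete and $p$-power torsion, so it is killed by a power of $p$ \cite{Bh}. The cone is also almost bounded, so some power of $p$ is the zero endomorphism of it. Hence~\eqref{eqn: dualizable} is an isomorphism after inverting $p$, since it is one for $Q$.

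Modulo $p^\eps$, the map~\eqref{eqn: dualizable} becomes the corresponding map for $P\otimes^{\mathbf{L}}A^+/p^\eps$, which is an almost isomorphism. A complex which is almost zero modulo $p^\eps$ and vanishes after inverting $p$ is almost zero, so Lemma~\ref{lemma: criterion} applies.
\end{proof}

\subsection{Determinants}\label{app: determinants}

Let $0<\eps\leq1$ or $\eps=\infty$, with the convention that $p^\infty=0$. An \emph{$\eps$-system} is a diagram $P_1\rightarrow P_0\leftarrow P_2$, where $P_i$ is an approximable complex over $A_i^+/p^\eps$, and the two maps are semilinear and become almost isomorphisms after extending scalars to $A_0^+/p^\eps$.

\begin{thm}\label{thm: determinant}
One can attach to every $\eps$-system $P$ an element $\delta(P)\in\HH$, with the following properties.
\begin{enumerate}
\item It is additive in cofiber sequences and invariant under almost isomorphisms.
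\item It is unchanged by derived reduction modulo $p^{\eps'}$, for $\eps'\leq\eps$.
\item If $p\eps\leq1$, and $P'$ is the $p\eps$-system obtained by transporting $P$ along the Frobenius isomorphisms $A_i^+/p^\eps\xrightarrow{\sim}A_i^+/p^{p\eps}$, then $\delta(P')=p\,\delta(P)$.
\item If $\eps=\infty$, then $\delta(P)$ is the constant sequence given by the determinant of the perfect complex $P[1/p]$ on $S$.
\end{enumerate}
\end{thm}

The approximations in Definition~\ref{def: approximable} may have unbounded rank as $\eta\rightarrow0$, so we work with sequences of matrices of unbounded size and controlled norm. This device is familiar from quantitative operator $K$-theory (see e.g.~\cite{OY}).

We identify two sequences if they agree for $n\gg0$. The norm of a matrix over $A$ is the maximum of the spectral norms of its entries. We call a sequence of matrices $(g_n)$ \emph{tame} if $\limsup\lVert g_n\rVert\leq1$, and \emph{small} if $\limsup\lVert g_n\rVert<1$. We write $\equiv$ for congruence modulo small sequences.

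Let $\cP^\infty(A)$ be the additive category whose objects are tame sequences $e=(e_n)$ of idempotent matrices, and whose morphisms $e\rightarrow e'$ are tame sequences $g$ with $g=e'ge$. Let $\cP^\eps(A)$ be its quotient by the ideal of morphisms with $\limsup\lVert g_n\rVert\leq\lvert p\rvert^\eps$, and let $\overline{\cP}(A)$ be its quotient by the small morphisms. Newton's method and the geometric series, applied termwise, show that idempotents and isomorphisms lift along these quotients. In particular, all three categories are idempotent complete.

Let $\Tors(A)$ be the Picard groupoid of sequences of $\cG$-torsors on $\Spa(A,A^+)$, with isomorphisms defined for $n\gg0$. For $e\in\cP^\infty(A)$, let $\det(e)\in\Tors(A)$ be the sequence of torsors attached to the line bundles $\det(\im e_n)$. An automorphism $g\equiv e$ of $e$ has determinant $\det(g_n+1-e_n)$, which lies in $1+A^{\circ\circ}$ for $n\gg0$. Signs are trivial in $\cG$, so we obtain a symmetric monoidal functor
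\[ \det\colon\overline{\cP}(A)^{\simeq}\rightarrow\Tors(A) \]
on the groupoid of isomorphisms. It is compatible with the maps $A_i\rightarrow A_0$.

For a matrix $g$, let $g^{(p)}$ be the matrix of $p$th powers of its entries. On tame sequences this operation respects sums and products modulo small sequences, so it defines an additive endofunctor $F$ of $\overline{\cP}(A)$.

\begin{lemma}\label{lemma: frobenius determinant}
There is a monoidal isomorphism $\det^{\otimes p}\cong\det\circ F$, compatible with the maps $A_i\rightarrow A_0$.
\end{lemma}
\begin{proof}
We first work at a rank-$1$ point, with residue field $L$. Let $m$ be an invertible matrix over $L$, of any size, with $\lVert m^{\pm1}\rVert\leq\kappa$. Suppose $\lVert m'-m^{(p)}\rVert\leq\theta$, where $\lvert p\rvert\kappa^p\leq\theta<\kappa^{-p}$. We claim that
\begin{equation}\label{eqn: frobenius det}
\det m'\in(\det m)^p(1+\mathfrak{m}_L).
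\end{equation}
Write $m=kDk'$, where $D$ is diagonal and $k,k'$ are invertible over $\cO_L$. Then $m'$ is within $\theta$ of $m''\coloneqq k^{(p)}D^pk'^{(p)}$, and $\lVert m''^{-1}\rVert\leq\kappa^p$. Hence $\det m'\in\det m''\cdot(1+\mathfrak{m}_L)$. Since $\det k^{(p)}$ is congruent to $(\det k)^p$ modulo $p$, and likewise for $k'$, the claim follows.

Now let $e\in\cP^\infty(A)$, and let $e'\equiv e^{(p)}$ be an idempotent representing $F(e)$. For each $n$, the space $\Spa(A,A^+)$ is covered by the opens on which a given Pl\"ucker coordinate of $\im e_n$ has maximal absolute value. On such an open, the columns of some matrix $b_n$ over $\cO^+$ form a basis of $\im e_n$, and a subset of the rows of $b_n$ forms the identity matrix. Let $b_n'$ consist of the same rows of $e_n$. Then
\[ b_n'b_n=1,\qquad b_nb_n'=e_n,\qquad\lVert b_n\rVert\leq1,\qquad\lVert b_n'\rVert\leq\lVert e_n\rVert. \]
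These bounds, and hence the congruences below, are uniform in the choice of open.

We have $b'^{(p)}e'b^{(p)}\equiv1$ and $e'b^{(p)}b'^{(p)}e'\equiv e'$. Thus for $n\gg0$ the columns of $e_n'b_n^{(p)}$ form a basis of $\im e_n'$. We define the isomorphism locally by sending the $p$th power of the generator given by $b_n$ to the generator given by $e_n'b_n^{(p)}$.

Let $g\colon e\rightarrow\tilde e$ be an isomorphism in $\cP^\infty(A)$, and choose $\tilde e'$, $\tilde b$, $\tilde b'$ for $\tilde e$ in the same way. Where both bases are defined, $g$ has matrix $m=\tilde b'gb$, and both $m$ and $m^{-1}$ are tame. The matrix $m'$ of $\tilde e'g^{(p)}e'$ in the new bases satisfies $m'\equiv m^{(p)}$. For $n\gg0$ we may apply~\eqref{eqn: frobenius det} at every rank-$1$ point, so $\det m_n'=(\det m_n)^p$ in $\cG$.

Taking $g$ to be the identity shows that our local isomorphisms glue and are independent of the choices. The general case shows that they are natural. They are compatible with restriction, and concatenating bases shows that they are compatible with direct sums.
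\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: determinant}]
Let $\Sigma$ be the multiplicative set of sequences $(p^{\eta_n})$ with $0\leq\eta_n\leq\infty$ and $\eta_n\rightarrow0$. It acts centrally on the stable $\infty$-category $\prod_nD(A^+/p^\eps)$. Invert $\Sigma$ and pass to the idempotent completion. The group of morphisms from $(M_n)$ to $(M_n')$ is then $\Sigma^{-1}\prod_n\Hom(M_n,M_n')$. It follows that the retracts of sequences of finite free modules form a full subcategory equivalent to $\cP^\eps(A)$, and that there are no morphisms of non-zero degree between them.

Let $\cD^\eps(A)$ be the thick subcategory they generate. It is equivalent to the category of bounded complexes in $\cP^\eps(A)$. By the Gillet--Waldhausen theorem~\cite[Theorem 1.11.7]{TT}, its connective $K$-theory is that of the split exact category $\cP^\eps(A)$, which is the group completion of $\cP^\eps(A)^{\simeq}$. The functor $\det$ therefore extends canonically to a map of connective spectra
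\[ K(\cD^\eps(A))\rightarrow\Tors(A), \]
compatible with the maps $A_i\rightarrow A_0$.

If $M$ is approximable, its constant sequence is a retract of a sequence of finite free complexes in degrees $[-c,c]$, so it lies in $\cD^\eps(A)$. An almost isomorphism induces an isomorphism of constant sequences. Thus an $\eps$-system $P$ defines an object of $\cD^\eps(A_1)\times_{\cD^\eps(A_0)}\cD^\eps(A_2)$. We define $\delta(P)$ to be the image of its class under
\[ K_0\bigl(\cD^\eps(A_1)\times_{\cD^\eps(A_0)}\cD^\eps(A_2)\bigr)\rightarrow\pi_0\bigl(\Tors(A_1)\times_{\Tors(A_0)}\Tors(A_2)\bigr)\rightarrow\HH, \]
where the second map is given by gluing torsors.

Property (1) holds by construction. Property (2) holds because the determinant factors through $\overline{\cP}(A)$ for every $\eps$. Transport along Frobenius preserves $\Sigma$ and induces the functor $F$ on $\overline{\cP}(A)$, so (3) follows from Lemma~\ref{lemma: frobenius determinant}.

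For (4), inverting $p$ termwise sends $\cD^\infty(A)$ to the category of sequences of perfect $A$-complexes defined for $n\gg0$. The usual determinant, taken termwise, then gives a second map $K(\cD^\infty(A))\rightarrow\Tors(A)$. It agrees with the first on $\cP^\infty(A)^{\simeq}$, compatibly with restriction. By the universal property of group completion, the two maps agree.
\end{proof}

\end{document}
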